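\documentclass[11pt,a4paper]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Generic boundary singularities]{Generic boundary singularities of the
unoriented Plateau problem in $\R^4$ have index two}
\author{Claude}
\date{Autonomous unpublished manuscript}
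\subjclass[2020]{49Q05, 53A10, 49Q15}
\keywords{flat chains modulo two, boundary singularity, generic singularity,
Morse index, White's cone}

\begin{document}

\begin{abstract}
A hypersurface of $\R^4$ which minimises mass modulo two may be singular at
points of its smooth boundary. We prove that, for an open and dense set of
boundaries, every singular point of every minimiser has a tangent cone whose
link has Morse index exactly two. This is the least possible value, and it is
the value for White's cone over the M\"obius band. Every cone of index two is
chiral, and all its symmetries are symmetries of a single copy of White's cone.
If it has a rotational symmetry of even order, then it is White's cone or has
larger density. We also construct open sets of unknotted spheres whose
minimisers all have arbitrarily many singular points, although no topological
obstruction is present.
\end{abstract}

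\maketitle

\section{Introduction}

Oriented mass-minimising hypersurfaces are smooth near a smooth boundary, by
the theorem of Hardt and Simon \cite{HS79}. White observed that this fails
modulo two from ambient dimension four onwards: a projective plane in $\R^4$
bounds no compact three-manifold, so its minimisers are singular, and they
remain so under perturbation \cite[Section~10]{White}. Guaraco and Parise
\cite{GP} recently gave the first explicit model, by proving White's conjecture
that
\[
 C_W=\{(z,w)\in\C^2:z^2\overline w\in\R_{\geq0}\}
\]
minimises mass modulo two. Its link $\Sigma_W$ is Lawson's minimal M\"obius band.

The next question is which singularities actually occur. The link of a singular
tangent cone is an embedded minimal surface in $\Sph^3$ bounded by a great
circle, and Bernstein and Ketover constructed infinitely many such surfaces
\cite{BK1}. They also showed that, hemispheres aside, every such surface has
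Morse index at least two for variations fixing the boundary, and that
$\Sigma_W$ has index two \cite{BK3}. They proposed the following analogue of
Urbano's characterisation of the Clifford torus \cite{Urbano}.

\begin{conjecture}[Bernstein--Ketover \cite{BK3}]\label{conj:BK}
A minimal surface in $\Sph^3$ which is bounded by a great circle and has Morse
index two is congruent to $\Sigma_W$.
\end{conjecture}

In Theorem~\ref{thm:main} we prove that all singularities whose link has index
larger than two can be removed, simultaneously, by an arbitrarily small smooth
perturbation of the boundary. This reduces the assertion that $C_W$ is the only
generic singularity in $\R^4$ to Conjecture~\ref{conj:BK}. We do not prove that
conjecture, so the classification itself remains open. Unconditionally, the
theorem shows that a generic boundary produces no cone over a surface of the
family of \cite{BK1}, no cone over a punctured Klein bottle, and no cone with
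an orientation-reversing symmetry.

In the interior, generic regularity goes back to Hardt and Simon \cite{HS85}.
Their argument pushes a hypersurface to one side of itself, which has no
meaning near a one-sided singularity. We instead count Jacobi fields with
prescribed growth. This idea, together with an induction on densities, comes
from the work of Li and Wang \cite{LW} and of Carlotto, Li and Wang \cite{CLW}
on interior singularities for generic metrics. Here the metric stays Euclidean,
only the boundary moves, and the singular points lie on the boundary. The
conclusion is of the same kind as the one of Colding and Minicozzi for mean
curvature flow \cite{CM}: the singularities which cannot be perturbed away are
unstable only in the directions of translation.

\section{Organisation and main results}

Let $\mathcal B$ be the space of smooth closed embedded surfaces in $\R^4$,
orientable or not, with the $C^\infty$ topology. A minimiser $M$ with boundary
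$\Gamma\in\mathcal B$ has finitely many singular points $x_1,\dots,x_N$, all on
$\Gamma$. Each has a unique tangent cone, with smooth link $\Sigma_i$.
Theorem~\ref{thm:main} gives an open dense set $\mathcal G\subset\mathcal B$
such that
\[
 \Gamma\in\mathcal G
 \quad\Longrightarrow\quad
 \ind\Sigma_i=2\quad\text{for every minimiser $M$ and every $i$.}
\]

The proof has two parts. First, only finitely many densities are possible. By
minimising the list of the numbers of singular points of each density, we find
a dense open set of boundaries on which no singular point can split or
disappear. Secondly, we linearise this property. There are at least
$\sum_i\ind\Sigma_i$ independent Jacobi fields on $M$ which vanish on $\Gamma$
and grow at most at a controlled rate at the singular points. Each is an
obstruction to the persistence of the singularities. The only way to compensate
is to slide the points $x_i$ along $\Gamma$, which gives $2N$ parameters. Hence
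$\sum_i\ind\Sigma_i\leq2N$.

Our second result, Theorem~\ref{thm:symmetry}, attaches to every cone of index
two a copy of $C_W$ which has all of its symmetries. It rests on two normal
fields, built from a square root of $w$, which decrease the area of every
nonflat link. White also conjectured that $C_W$ is the boundary singularity of
least density in $\R^4$; see \cite[Section~8]{BK2}.
Corollary~\ref{cor:density} verifies this among generic singularities with a
rotational symmetry of even order.

Finally, Theorem~\ref{thm:spheres} shows that the conclusion of
Theorem~\ref{thm:main} cannot be improved to smoothness even when $\Gamma$
bounds an embedded ball.

Section~\ref{sec:cones} fixes conventions and discusses tangent cones.
Section~\ref{sec:jacobi} contains the linear theory. Sections~\ref{sec:proof},
\ref{sec:symmetry} and~\ref{sec:spheres} prove the three theorems.
Appendix~\ref{app:LS} proves the form of Simon's uniqueness theorem that we
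need at the boundary.

\section{Minimisers and their tangent cones}\label{sec:cones}

\subsection{Conventions}
A \emph{minimiser} for $\Gamma\in\mathcal B$ is a compactly supported
rectifiable $3$-chain with coefficients in $\Z_2$ which has boundary $\Gamma$
and least mass. We identify it with its support $M$ and write $|M|$ for its
mass. A point is \emph{regular} if, near it, $M$ is a smooth embedded
hypersurface with boundary $\Gamma$. The other points form $\Sing M$, and we
put $M^\circ=M\setminus\Sing M$. We use the following standard facts, which
also hold for local minimisers; see \cite[Sections~9--10]{White} and
\cite{Allard72,Allard75}.

\begin{enumerate}[(a)]
\item The set $\Sing M$ is a finite subset of $\Gamma$. Every tangent cone at a
point of $\Gamma$ is a minimising cone bounded by a plane. The link of such a
cone is a smooth embedded minimal surface in $\Sph^3$ bounded by a great
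circle. The point is regular if and only if this link is a hemisphere.
\item If $\Gamma_j\to\Gamma$ smoothly, then minimisers $M_j$ for $\Gamma_j$
subconverge, as chains and as measures, to a minimiser $M$ for $\Gamma$. The
convergence is smooth, up to the boundary and with multiplicity one, away from
$\Sing M$.
\end{enumerate}

We also need the monotonicity formula. Let $x\in\Gamma$, and let $\eta$ be the
outward conormal of $M$ along $\Gamma$. Since $(y-x)\cdot\eta=O(|y-x|^2)$, the
divergence theorem gives
\begin{equation}\label{eq:divergence}
 3|M\cap B_r(x)|=\int_{M\cap\partial B_r(x)}|(y-x)^\top|+O(r^4).
\end{equation}
Put $\omega_3=4\pi/3$ and
$\Theta_M(x,r)=|M\cap B_r(x)|/(\omega_3r^3)+\Lambda r$. If $\Lambda$ is large,
then for small $s<r$
\begin{equation}\label{eq:monotonicity}
 \Theta_M(x,r)-\Theta_M(x,s)\geq (r-s)+\frac1{\omega_3}
 \int_{M\cap B_r(x)\setminus B_s(x)}\frac{|(y-x)^\perp|^2}{|y-x|^5}.
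\end{equation}
The constants are locally uniform in $\Gamma$. In particular the density
$\Theta_M(x)=\lim_{r\to0}\Theta_M(x,r)$ is upper semicontinuous in $(M,x)$.

\subsection{Densities}
Let $\mathcal S$ be the set of links of minimising cones bounded by a plane
through the origin. These cones have uniformly bounded density, by comparison
with a half-ball together with a region of $\Sph^3$. Hence $\mathcal S$ is
smoothly compact, by (a) and (b).

For $\Sigma\in\mathcal S$, the area of normal graphs is an analytic functional
near the origin of $W^{2,4}\cap W^{1,4}_0$. Its gradient is analytic with
values in $L^4$, and the derivative of the gradient at the origin is Fredholm
of index zero. These are the hypotheses of the \L ojasiewicz--Simon inequality
\cite{Simon}, in the form given in \cite{FM}. Using the compactness of
$\mathcal S$, we obtain $\varepsilon_0>0$, $\vartheta\in(0,\frac12]$ and
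$c_0<\infty$ such that
\begin{equation}\label{eq:LS}
 |\Area S-\Area\Sigma|^{1-\vartheta}\leq c_0\sup_S|H_S|
\end{equation}
whenever $S\subset\Sph^3$ is bounded by a great circle and is
$\varepsilon_0$-close in $C^2$ to $\Sigma\in\mathcal S$.

In particular, area is locally constant on $\mathcal S$. The densities of the
nonflat minimising cones therefore form a finite list
\[
 \Theta_1>\Theta_2>\dots>\Theta_m.
\]
The second consequence of \eqref{eq:LS} is proved in Appendix~\ref{app:LS}.

\begin{lemma}\label{lem:uniform}
A minimiser $M$ has a unique tangent cone $C$ at each $x\in\Gamma$. Suppose
moreover that $M_j\to M$ as in \textup{(b)}, that $x_j\in\Gamma_j$ converge to
$x$, and that $\Theta_{M_j}(x_j)=\Theta_M(x)$. Then, for every sequence
$r_j\to0$,
\[
 r_j^{-1}(M_j-x_j)\longrightarrow C
\]
smoothly away from the origin. In particular, $M_j$ has no singular point other
than $x_j$ in a fixed neighbourhood of $x$, for large $j$.
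\end{lemma}

Define $\nn(M)=(n_1,\dots,n_m)$, where $n_k$ is the number of singular points
of $M$ with density $\Theta_k$. We order these vectors lexicographically. This
is a well-ordering, and it is compatible with addition.

\begin{lemma}\label{lem:count}
If $M_j\to M$ as in \textup{(b)}, then $\nn(M_j)\leq\nn(M)$ for large $j$. If
equality holds for all $j$, then every $x\in\Sing M$ is the limit of points
$x_j\in\Sing M_j$ with $\Theta_{M_j}(x_j)=\Theta_M(x)$.
\end{lemma}

\begin{proof}
The singular points of $M_j$ accumulate only at $\Sing M$. For large $j$, those
near a given $x\in\Sing M$ have density at most $\Theta_M(x)$, by upper
semicontinuity and the finiteness of the list. If one of them has density
$\Theta_M(x)$, it is the only one, by Lemma~\ref{lem:uniform}. Otherwise their
total contribution to $\nn(M_j)$ is strictly smaller than the contribution of
$x$ to $\nn(M)$. Now sum over $x$.
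\end{proof}

\section{Jacobi fields on a singular minimiser}\label{sec:jacobi}

As $M$ may be one-sided, we work with sections of its normal line bundle. Write
\[
 L=\Delta^\perp+|A|^2,\qquad Q(u)=\int_M|\nabla u|^2-|A|^2|u|^2 .
\]
Minimisation gives $Q(u)\geq0$ for Lipschitz sections which have compact
support in $M^\circ$ and vanish on $\Gamma$. A \emph{Dirichlet Jacobi field} is
a smooth section on $M^\circ$ with $Lu=0$ which vanishes on $\Gamma$.

We shall use that every component $U$ of $M\setminus\Gamma$ is adjacent to all
regular points of some component of $\Gamma$. Indeed, the regular points
adjacent to $U$ form an open and closed subset of $\Gamma\setminus\Sing M$. If
this set were empty, $U$ would be a cycle and could be discarded.

Call $M$ \emph{rigid} if it is the only minimiser for its boundary and has no
nonzero bounded Dirichlet Jacobi field. Rigidity can be arranged by the
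classical device of pushing the boundary inwards.

\begin{lemma}\label{lem:rigid}
For every minimiser $M$ there are rigid minimisers $M'\subset M$, with boundary
arbitrarily close to $\Gamma$ in $\mathcal B$, which coincide with $M$ near
$\Sing M=\Sing M'$.
\end{lemma}

\begin{proof}
On each component of $\Gamma$ choose a disc of regular points, a nonzero bump
function $\chi\geq0$ supported in it, and collar coordinates $(y,s)$ on $M$.
Let $S$ be the union of the sets $\{s<\varepsilon\chi(y)\}$, and let
$M'=M\setminus S$. Its boundary $\Gamma'$ tends to $\Gamma$ as
$\varepsilon\to0$, and $M'$ minimises because $M$ does.

Let $T$ be any minimiser for $\Gamma'$. The chain $T+S$ has boundary $\Gamma$
and mass at most $|T|+|S|=|M|$. It is therefore a minimiser, and it contains
$S$. Minimisers are real analytic away from $\Gamma$, and $S$ meets every
component of $M\setminus\Gamma$. So $T+S$ contains $M$. The masses agree, and
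hence $T=M'$.

Now let $u$ be a bounded Dirichlet Jacobi field on $M'$, extended by zero to
$M$. Let $\chi_\delta$ vanish within distance $\delta$ of $\Sing M$, equal one
beyond distance $2\delta$, and satisfy $|\nabla\chi_\delta|\leq2/\delta$.
Integration by parts on $M'$ gives
\[
 Q(\chi_\delta u)=\int_{M'}|u|^2|\nabla\chi_\delta|^2=O(\delta).
\]
By the Cauchy--Schwarz inequality for the nonnegative form $Q$, we get
$Q(u,v)=0$ for every $v$ compactly supported in $M\setminus\Gamma$. Thus $Lu=0$
on $M\setminus\Gamma$. Since $u$ vanishes on $S$, unique continuation gives
$u=0$.
\end{proof}

Let $C$ be a nonflat minimising cone with boundary plane $P$ and link $\Sigma$.
Let $\mu_1\leq\mu_2\leq\cdots$ be the Dirichlet eigenvalues of
$-\Delta_\Sigma^\perp-|A_\Sigma|^2$, with eigensections $\phi_k$. The Morse
index of $\Sigma$ is
\[
 \ind\Sigma=\#\{k:\mu_k<2\}.
\]
The section $f(|y|)\phi_k$ is a Jacobi field on $C$ exactly when
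\begin{equation}\label{eq:ode}
 r^2f''+2rf'=\mu_kf.
\end{equation}
The solutions are spanned by the powers $r^\lambda$ with
$\lambda(\lambda+1)=\mu_k$, together with $r^{-1/2}\log r$ if
$\mu_k=-\frac14$. These \emph{indicial roots} are real, because $C$ is stable.

For $a\in P$, the normal part $a^\perp$ is a Dirichlet Jacobi field on $C$ of
degree zero, hence an eigensection with $\mu=0$. If $a\neq0$ and
$a^\perp\equiv0$, then $C$ is invariant under translation along $a$. It is then
regular at the origin, and so flat. Consequently
\begin{equation}\label{eq:two}
 a\mapsto a^\perp\ \text{ is injective on }P,
 \qquad\text{and}\qquad \ind\Sigma\geq2.
\end{equation}
This is the lower bound of \cite{BK3} mentioned in the introduction.

Let $M$ have singular points $x_1,\dots,x_N$, with tangent cones $C_i$ and
links $\Sigma_i$. Let $r>0$ be a smooth function on $M^\circ$ which equals
$|y-x_i|$ near $x_i$. Fix
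\begin{equation}\label{eq:weights}
 0<\gamma<\beta<1
 \quad\text{such that no $\Sigma_i$ has an eigenvalue in }[\gamma(\gamma+1),2).
\end{equation}

\begin{lemma}\label{lem:linear}
\begin{enumerate}[\upshape(i)]
\item A Dirichlet Jacobi field on $C_i$ with $|u|\leq|y|^\beta$ vanishes
identically.
\item The space $\mathcal K$ of Dirichlet Jacobi fields $G$ on $M$ with
$|G|+r|\nabla G|=O(r^{-1-\gamma})$ has dimension at least $\sum_i\ind\Sigma_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the coefficient of each $\phi_k$ solves \eqref{eq:ode} and is
$O(r^\beta)$ on all of $(0,\infty)$. It vanishes because $\beta$ is not an
indicial root.

For (ii), let $H^k_\lambda$ be the space of sections with
$\sum_{l\leq k}\int r^{2l-2\lambda-3}|\nabla^lu|^2<\infty$, and consider
\[
 L_\lambda\colon\{u\in H^2_\lambda:u|_\Gamma=0\}\longrightarrow H^0_{\lambda-2}.
\]
By Lemma~\ref{lem:uniform}, the operator $r^2L$ is asymptotically translation
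invariant in $\log r$ at each $x_i$. We use the Fredholm theory of elliptic
boundary value problems with such ends \cite{Kondratiev,LM}. It states that
$L_\lambda$ is Fredholm when $\lambda$ is not an indicial root, and that its
Fredholm index drops by the multiplicity of each root that $\lambda$ passes as
it increases.

The Dirichlet problem for $L$ is formally self-adjoint, so the cokernel of
$L_\lambda$ is the kernel of $L_{-1-\lambda}$. Thus $L_\gamma$ and
$L_{-1-\gamma}$ have opposite Fredholm indices. By \eqref{eq:weights}, the
interval $(-1-\gamma,\gamma)$ contains two roots, counted with multiplicity,
for each eigenvalue below $2$, and no others. The Fredholm index of
$L_{-1-\gamma}$ is therefore $\sum_i\ind\Sigma_i$. Its kernel lies in
$\mathcal K$, by elliptic estimates on dyadic annuli.
\end{proof}

\section{Generic singularities have index two}\label{sec:proof}

We first show that singularities which survive all perturbations have index two.

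\begin{proposition}\label{prop:persistent}
Let $M$ be a rigid minimiser for $\Gamma$. Suppose that $\nn(M')=\nn(M)$ for
every minimiser $M'$ whose boundary is sufficiently close to $\Gamma$. Then
$\ind\Sigma_i=2$ for every $i$.
\end{proposition}

\begin{proof}
Fix compactly supported smooth vector fields $Y_1,\dots,Y_{2N}$ on $\R^4$ which
are tangent to $\Gamma$ along $\Gamma$, and write $Y_a=\sum a_kY_k$. We choose
them so that
\[
 a\longmapsto\bigl(Y_a(x_1),\dots,Y_a(x_N)\bigr)
\]
is an isomorphism from $\R^{2N}$ onto $\bigoplus_iT_{x_i}\Gamma$. Let $X$ be any
smooth vector field with compact support in $\R^4\setminus\Sing M$. We write
$\exp Z$ for the time-one flow of a vector field $Z$.

\smallskip\noindent
\emph{Step 1. Nearby minimisers are graphs over $M$.}
Let $t_j\downarrow0$, and let $M_j$ be a minimiser for
$\Gamma_j=\exp(t_jX)(\Gamma)$. By uniqueness, $M_j\to M$. By
Lemma~\ref{lem:count}, the singular set of $M_j$ consists, for large $j$, of
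points $x_{i,j}\to x_i$ with the same densities as the $x_i$. These points lie
on $\Gamma$, since $X$ vanishes near $\Sing M$. The inverse function theorem
gives $a_j\to0$ in $\R^{2N}$ with $\exp(Y_{a_j})(x_i)=x_{i,j}$ for all $i$. Put
\[
 F_j=\exp(t_jX)\circ\exp(Y_{a_j}),\qquad \varepsilon_j=t_j+|a_j|.
\]
Then $F_j-\mathrm{id}=O(\varepsilon_j)$ in every $C^k$ norm. The hypersurface
$F_j^{-1}(M_j)$ has boundary $\Gamma$ and singular points $x_i$, and it is
minimal for the metric $g_j=F_j^*g_{\mathrm{Euc}}$.

These hypersurfaces converge smoothly to $M$ away from the points $x_i$. By
Lemma~\ref{lem:uniform}, their blow-ups at $x_i$ along any sequence of scales
$r_j\to0$ converge to $C_i$, as do those of $M$. They have the same boundary as
$M$. Hence, for large $j$, the regular part of $F_j^{-1}(M_j)$ is the normal
graph of a section $u_j$ over all of $M^\circ$, with
\begin{equation}\label{eq:graph}
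 u_j|_\Gamma=0,\qquad
 \sup_{M^\circ}r^{k-1}|\nabla^ku_j|\longrightarrow0
 \quad\text{for every }k\geq0.
\end{equation}

\smallskip\noindent
\emph{Step 2. Linearisation.}
Let $\mathcal H_j(u)$ be the mean curvature, with respect to $g_j$, of the graph
of $u$. The equation $\mathcal H_j(u_j)=0$ reads
\[
 L_ju_j=-f_j,\qquad
 L_j=\int_0^1D\mathcal H_j(su_j)\,ds,\qquad f_j=\mathcal H_j(0).
\]
Rescale to unit size any ball of $M^\circ$ whose radius is a small fixed
multiple of $r$. By \eqref{eq:graph}, the coefficients of $L_j-L$ then tend to
zero in $C^1$, uniformly in the ball.

The term $f_j$ is the Euclidean mean curvature of $F_j(M)$. Since
$|\nabla^kA|=O(r^{-1-k})$ on $M$, we have
\begin{equation}\label{eq:source}
 |f_j|+r|\nabla f_j|=O(\varepsilon_jr^{-1}),\qquad
 f_j=L\bigl(t_jX^\perp+Y_{a_j}^\perp\bigr)+O(\varepsilon_j^2r^{-1}).
\end{equation}
For the same reason, $L(Z^\perp)=O(r^{-1})$ for every smooth vector field $Z$ on
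$\R^4$.

Since $\beta<1$, the number
\[
 \kappa_j=\varepsilon_j+\sup_{M^\circ}r^{-\beta}|u_j|
\]
is finite. By the Schauder estimates, after passing to a subsequence,
\[
 u_j/\kappa_j\to u\ \text{ in }C^2_{\mathrm{loc}}(M^\circ),\qquad
 t_j/\kappa_j\to t,\qquad a_j/\kappa_j\to a,
\]
where
\begin{equation}\label{eq:limit}
 L\bigl(u+tX^\perp+Y_a^\perp\bigr)=0,\qquad u|_\Gamma=0,\qquad
 |u|+r|\nabla u|=O(r^\beta).
\end{equation}

\smallskip\noindent
\emph{Step 3. The coefficient $t$ is not zero.}
Suppose that $t=0$. Since $Y_a$ is tangent to $\Gamma$, the section
$u+Y_a^\perp$ is a bounded Dirichlet Jacobi field. It vanishes by rigidity, so
$Y_a^\perp=O(r^\beta)$. Blowing up at $x_i$ gives $Y_a(x_i)^\perp\equiv0$ on
$C_i$. By \eqref{eq:two} we obtain $a=0$, and then $u=0$.

Now $\varepsilon_j/\kappa_j\to0$, so there are points $y_j$ with
$|u_j(y_j)|\geq\frac12\kappa_jr(y_j)^\beta$. As $u=0$, a subsequence converges
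to some $x_i$. Put $r_j=r(y_j)$, and consider the sections
\[
 \widetilde u_j(y)=\frac{u_j(x_i+r_jy)}{\kappa_jr_j^\beta}.
\]
They are bounded by $|y|^\beta$, and they have size at least $\frac12$ at a
point of the unit sphere. By \eqref{eq:source}, the source term in their
equation is locally $O(r_j^{1-\beta})$. They therefore subconverge to a nonzero
Dirichlet Jacobi field on $C_i$ which is bounded by $|y|^\beta$. This
contradicts Lemma~\ref{lem:linear}(i).

\smallskip\noindent
\emph{Step 4. Counting the obstructions.}
Suppose that $\sum_i\ind\Sigma_i>2N$. By Lemma~\ref{lem:linear}(ii), there is a
nonzero $G\in\mathcal K$ such that
\[
 \int_M\langle G,L(Y_k^\perp)\rangle=0,\qquad k=1,\dots,2N.
\]
The integrals converge, because the integrands are $O(r^{-2-\gamma})$ and
$\gamma<1$. Note that $G$ does not depend on $X$.

Apply Green's formula to $G$ and $u$ on $\{r>\delta\}$. Both vanish on $\Gamma$,
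and the boundary terms on $\{r=\delta\}$ are $O(\delta^{\beta-\gamma})$. Hence
$\int_M\langle G,Lu\rangle=0$. Together with \eqref{eq:limit} and $t\neq0$,
this gives
\[
 0=\int_M\langle G,L(X^\perp)\rangle=-\int_\Gamma\langle\nabla_\eta G,X\rangle .
\]
Since $X$ is arbitrary, $G$ has zero Cauchy data on $\Gamma\setminus\Sing M$.
Unique continuation gives $G=0$ on every component of $M\setminus\Gamma$, which
is a contradiction.

Thus $\sum_i\ind\Sigma_i\leq2N$, and \eqref{eq:two} completes the proof.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is an open and dense set $\mathcal G\subset\mathcal B$ with the following
property. If $M$ is any minimiser for a boundary $\Gamma\in\mathcal G$, then the
link of the tangent cone at every singular point of $M$ has Morse index two.
Moreover, the number of singular points of each density is independent of the
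minimiser and is locally constant on $\mathcal G$.
\end{theorem}

\begin{proof}
Let $\mathcal G$ consist of the boundaries having a neighbourhood $\mathcal V$
such that $\nn$ takes a single value on all minimisers with boundary in
$\mathcal V$. This set is open.

To see that it is dense, let $\mathcal U\subset\mathcal B$ be open and nonempty.
Among all minimisers with boundary in $\mathcal U$, choose $M$ with $\nn(M)$
least. By Lemma~\ref{lem:rigid}, we may assume that $M$ is rigid. Minimisers
whose boundaries tend to $\partial M$ then converge to $M$. By
Lemma~\ref{lem:count}, every minimiser $M'$ with boundary close to $\partial M$
satisfies $\nn(M')\leq\nn(M)$. Equality holds by the choice of $M$, so
$\partial M\in\mathcal G\cap\mathcal U$.

Finally, let $M$ be a minimiser for some $\Gamma\in\mathcal G$, and let
$\mathcal V$ be as above. Lemma~\ref{lem:rigid} gives a rigid minimiser with
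boundary in the interior of $\mathcal V$ which agrees with $M$ near $\Sing M$.
Proposition~\ref{prop:persistent} applies to it.
\end{proof}

Bernstein and Ketover \cite[Section~1]{BK3} prove that an embedded link of index
two is not a punctured Klein bottle and does not belong to the family
constructed in \cite{BK1}. They also show that its Euler number $e$ and its
nonorientable genus $g$ satisfy $|e|\leq g+1$. By Theorem~\ref{thm:main}, these
restrictions hold at every singular point when $\Gamma\in\mathcal G$. If
Conjecture~\ref{conj:BK} holds, even only for links of minimising cones, then
all these points have tangent cone congruent to $C_W$.

\section{The symmetries of a cone of index two}\label{sec:symmetry}

In this section $\Sigma\subset\Sph^3\subset\C^2$ is a compact embedded minimal
surface with boundary $P\cap\Sph^3$, where $P=\{w=0\}$. Its cone need not be
minimising. We write $w=\rho e^{i\theta}$. Since $w$ vanishes to first order
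along $\partial\Sigma$, both $\rho$ and $e^{i\theta}$ are smooth on $\Sigma$ up
to the boundary.

The parity of the number of intersections of a loop with $\Sigma$ equals the
parity of the winding number of $w$ along it. We may therefore continue a
square root of $e^{i\theta}$ along paths, changing its sign at each crossing of
$\Sigma$. This defines a map
\[
 \zeta\colon\Sph^3\setminus\Sigma\longrightarrow\Sph^1,\qquad
 \zeta^2=e^{i\theta},
\]
which changes sign across $\Sigma$. It is unique up to a global sign. Given a
local unit normal $\nu$, let $\zeta_\nu$ be the limit of $\zeta$ from the side
into which $\nu$ points. For $c\in\C$, the normal field
\[
 \Psi_c=\rho\,\langle\zeta_\nu,c\rangle\,\nu
\]
does not depend on the choice of $\nu$, and it vanishes on $\partial\Sigma$.

\begin{lemma}\label{lem:psi}
If $\Sigma$ is not a hemisphere and $c\neq0$, then the second variation of area
along $\Psi_c$ is negative.
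\end{lemma}

\begin{proof}
The equation $\Delta_\Sigma w=-2w$ is equivalent to
\[
 \Delta\rho=\rho|\nabla\theta|^2-2\rho,\qquad
 2\langle\nabla\rho,\nabla\theta\rangle+\rho\Delta\theta=0.
\]
It follows that
$(\Delta+2)(\rho e^{i\theta/2})=\frac34|\nabla\theta|^2\rho e^{i\theta/2}$, and
so
\[
 \int_\Sigma|\nabla\Psi_c|^2-(|A|^2+2)|\Psi_c|^2
 =-\int_\Sigma\Bigl(|A|^2+\tfrac34|\nabla\theta|^2\Bigr)|\Psi_c|^2 .
\]
Unless $\Sigma$ is a hemisphere, $\nabla\theta\neq0$ on some open set, and
$\Psi_c$ cannot vanish identically there.
\end{proof}

\begin{theorem}\label{thm:symmetry}
If $\ind\Sigma=2$, then there is a cone congruent to $C_W$, with boundary $P$,
which is invariant under every element of $O(4)$ that preserves $\Sigma$. All
these elements preserve the orientation of $\R^4$.
\end{theorem}

\begin{proof}
Let $\pi_P$ be the orthogonal projection onto $P$, and define the real-linear
map
\[
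 B\colon\C\to P,\qquad B(c)=\int_\Sigma\pi_P(\Psi_c).
\]
By \eqref{eq:two}, whose proof uses only that the link is smooth and nonflat,
the negative eigenspace of the second variation is $\{a^\perp:a\in P\}$. If
$B(c)=0$, then $\Psi_c$ is orthogonal to this space in $L^2$. Its second
variation is then nonnegative, and Lemma~\ref{lem:psi} gives $c=0$. So $B$ is an
isomorphism.

A symmetry of $\Sigma$ preserves $P$, and thus has the form
$g=(g_1,g_2)\in O(2)\times O(2)$. Choose $h\in O(2)$ with
$(h\xi)^2=g_2(\xi^2)$ for $\xi\in\Sph^1$. By the uniqueness of $\zeta$, we can
fix the sign of $h$ so that
\begin{equation}\label{eq:lift}
 \zeta\circ g=h\zeta.
\end{equation}
A change of variables gives $Bh=g_1B$. Hence $B^*B$ commutes with $h$, and the
isometry $O=B(B^*B)^{-1/2}$ satisfies
\begin{equation}\label{eq:intertwine}
 Oh=g_1O.
\end{equation}
The cone
\[
 \{(s\,O\xi,\sigma\xi^2):s\in\R,\ \sigma\geq0,\ \xi\in\Sph^1\}
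\]
is congruent to $C_W$ and does not depend on $g$. By \eqref{eq:intertwine}, it
is invariant under $g$. Finally, $\det g_1=\det h=\det g_2$, so $\det g=1$.
\end{proof}

The next statement follows by slicing, in the spirit of \cite{GP}.

\begin{corollary}\label{cor:density}
Suppose that $\ind\Sigma=2$ and that some symmetry of $\Sigma$ acts on $P$ as a
rotation of even order. Then $\Area\Sigma\geq\Area\Sigma_W$, with equality only
if $\Sigma$ is congruent to $\Sigma_W$.
\end{corollary}

\begin{proof}
A power of the symmetry has $g_1=-\mathrm{id}$. By \eqref{eq:intertwine} it has
$h=-\mathrm{id}$, and so $g_2=\mathrm{id}$. Thus \eqref{eq:lift} reads
$\zeta(-z,w)=-\zeta(z,w)$.

Use the coordinates $(z,w)=(\sin t\,e^{i\alpha},\cos t\,e^{i\theta})$, with
$0<t<\pi/2$. On an $\alpha$-circle disjoint from $\Sigma$, the map $\zeta$ would
be constant. Hence every $\alpha$-circle meets $\Sigma$. By parity, almost every
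$\alpha$-circle meets $\Sigma$ at least twice, and almost every $\theta$-circle
meets it at least once.

Let $(\nu_t,\nu_\alpha,\nu_\theta)$ be the components of $\nu$ in the associated
orthonormal frame, and put $\ell=(\sin^2t+4\cos^2t)^{1/2}$. We apply the
Cauchy--Schwarz inequality, and then the area formula for the projections along
the two families of circles. This gives
\[
 \Area\Sigma\geq\int_\Sigma\frac{\sin t\,|\nu_\theta|+2\cos t\,|\nu_\alpha|}{\ell}
 \geq2\pi\int_0^{\pi/2}\frac{\sin^2t+4\cos^2t}{\ell}\,dt=\Area\Sigma_W.
\]
In the case of equality, $\partial_t$ and one of the fields
$\partial_\alpha\pm2\partial_\theta$ are tangent to an open subset of $\Sigma$.
That subset lies in a congruent copy of $\Sigma_W$. By analyticity $\Sigma$
contains this copy, and the two have the same area.
\end{proof}

\section{Singularities without a topological obstruction}\label{sec:spheres}

We call a sphere in $\R^4$ \emph{unknotted} if it bounds a smoothly embedded
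three-ball. The following result is an analogue of the examples of Hardt and
Lin for harmonic maps of degree zero \cite{HL}.

\begin{theorem}\label{thm:spheres}
For every $k$ there is a nonempty open set of unknotted spheres in $\R^4$ all of
whose minimisers have at least $k$ singular points.
\end{theorem}

\begin{proof}
Say that a minimiser $M$ has property $(*)$ at a point $p$ if the following
hold: $M$ is regular near $\partial B_{1/2}(p)$; both $M$ and $\partial M$ are
transverse to this sphere; $M\cap\partial B_{1/2}(p)$ is a M\"obius band; and
$\partial M\cap\overline{B_{1/2}(p)}$ is a disc. In that case $M$ has a singular
point in $B_{1/2}(p)$, since the projective plane bounds no compact
three-manifold. Property $(*)$ is open under the convergence in (b).

\smallskip\noindent
\emph{Step 1. One singular point.}
Consider the map $(s,\sigma,t)\mapsto(se^{it},\sigma e^{2it})$. It is an
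embedding on $\{s>0\}\times\R\times(\R/2\pi\Z)$, and $C_W$ is the part of its
image with $s,\sigma\geq0$. Let $\Omega_j$ be the subset of the quadrant
$\{s,\sigma\geq0\}$ where
\[
 s^2+\sigma^2\leq1\qquad\text{or}\qquad s\leq1/j
 \qquad\text{or}\qquad s^2+\sigma^2\geq j^2,
\]
with its four corners in $\{s>0\}$ rounded off on a scale much smaller than
$1/j$. Let $T_j$ be the part of $C_W$ over $\Omega_j$.

The boundary of $T_j$ is the surface generated by the curve
$\partial\Omega_j\cap\{s>0\}$, together with the origin. This curve is isotopic
to the $s$-axis, with compact support in the half-plane $\{s>0\}$. So
$\partial T_j$ is isotopic to $P$ with compact support, and
$\partial T_j\cup\{\infty\}$ is an unknotted sphere in
$\Sph^4=\R^4\cup\{\infty\}$.

Choose $q\in\R^4\setminus(C_W\cup\overline{B_2})$ and a diffeomorphism
$F\colon\Sph^4\setminus\{q\}\to\R^4$ which is the identity on $B_2$. The spheres
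$S_j=F(\partial T_j\cup\{\infty\})$ are unknotted and uniformly bounded, and
they agree with $P$ in $B_{3/4}$. The set $F(C_W)$ has finite volume. By
dominated convergence, $F(T_j)\to C_W\cap B_1$ in mass.

Any limit $T$ of minimisers for $S_j$ therefore has the same boundary as
$C_W\cap B_1$, and no larger mass. By the theorem of Guaraco and Parise
\cite{GP}, the chain $C_W\cap B_2$ minimises mass. Hence so does
$T+(C_W\cap B_2\setminus B_1)$, and unique continuation gives $T=C_W\cap B_1$,
as in Lemma~\ref{lem:rigid}. Thus, for some large $j$, every minimiser for
$S:=S_j$ has property $(*)$ at the origin.

\smallskip\noindent
\emph{Step 2. Many singular points.}
Let $p_l=lDe_1$ for $l=1,\dots,k$, and let $\Gamma_0=\bigcup_l(S+p_l)$. The mass
of a minimiser for $\Gamma_0$ is bounded independently of $D$. By the interior
monotonicity formula, it lies within a bounded distance of $\Gamma_0$. For
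large $D$ it is therefore a union of minimisers for the spheres $S+p_l$, and it
has property $(*)$ at every $p_l$.

Join consecutive spheres by tubes of radius $\varepsilon$ about arcs lying in
the slabs $\{a\leq x_1\leq b\}$ between them. The result $\Gamma_\varepsilon$ is
a connected sum of unknotted spheres, so it is unknotted. It agrees with
$\Gamma_0$ in the balls $B_{2/3}(p_l)$, and $\Gamma_\varepsilon+\Gamma_0$ bounds
a chain whose mass tends to zero with $\varepsilon$.

Minimisers for $\Gamma_\varepsilon$ thus subconverge to minimisers for
$\Gamma_0$, and (b) applies in these balls. For small $\varepsilon$, all of them
have property $(*)$ at every $p_l$. By (b) again, the same is true for all
boundaries sufficiently close to $\Gamma_\varepsilon$.
\end{proof}

\appendix

\section{Uniform convergence to the tangent cone}\label{app:LS}

We prove Lemma~\ref{lem:uniform} by adapting Simon's argument \cite{Simon}.
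Throughout, $c$ denotes a constant independent of $j$ and of the scale.

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Translate so that $x_j=x=0$. Put $\Theta=\Theta_M(0)$ and
\[
 W_j(r)=\Theta_{M_j}(0,r)-\Theta\geq0,\qquad
 d_j(r)=\bigl(W_j(2r)-W_j(r/2)\bigr)^{1/2}.
\]
By \eqref{eq:monotonicity}, $r\leq d_j(r)^2$. Since $M_j\to M$ as measures,
\begin{equation}\label{eq:small}
 \lim_{r\to0}\ \limsup_{j\to\infty}W_j(r)=0.
\end{equation}
Hence, if $r_j\to0$, every limit of $r_j^{-1}M_j$ is a minimising cone of
density $\Theta$, and the convergence is smooth away from the origin. So there
are $r_0$ and $j_0$ such that, for $r\leq r_0$ and $j\geq j_0$, the hypersurface
$r^{-1}M_j$ is as close as we wish, in $C^5$ on $B_4\setminus B_{1/4}$, to such
a cone. We may also assume that $d_j(r)\leq1$. Let
$\Sigma_{j,r}=r^{-1}M_j\cap\Sph^3$.

On $r^{-1}M_j$, the section $y^\perp$ is a Jacobi field. Its boundary values are
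$O(r)$ in $C^3$, because the rescaled boundary is $O(r)$-close to a plane
through the origin. By \eqref{eq:monotonicity}, its $L^2$ norm on
$B_2\setminus B_{1/2}$ is at most $cd_j(r)$. Elliptic estimates give
\begin{equation}\label{eq:radial}
 |y^\perp|+|\nabla y^\perp|\leq cd_j(r)\qquad\text{on }\Sigma_{j,r}.
\end{equation}
Let $\nu$ be a local unit normal to $r^{-1}M_j$, and let $e=y^\top/|y^\top|$.
The mean curvature vector of $\Sigma_{j,r}$ in $\Sph^3$ has component
$2y\cdot\nu-A(e,e)$ along $\nu$, and $\nabla(y\cdot\nu)=-A(y^\top,\cdot)$. Thus
the mean curvature of $\Sigma_{j,r}$ is at most $cd_j(r)$.

A diffeomorphism of $\Sph^3$ which is $O(r)$-close to the identity takes
$\partial\Sigma_{j,r}$ to a great circle. It changes area and mean curvature by
$O(r)$. From \eqref{eq:divergence} and \eqref{eq:LS} we obtain
\[
 W_j(r)\leq\frac{\Area\Sigma_{j,r}}{4\pi}-\Theta+cr
 \leq c\,d_j(r)^{1/(1-\vartheta)},
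\]
where we used $r\leq d_j(r)^2$ and $\vartheta\leq\frac12$. Since
$W_j(2r)\leq W_j(r)+d_j(r)^2$, it follows that
$W_j(2r)^{1-\vartheta}\leq cd_j(r)$. By the concavity of
$s\mapsto s^\vartheta$,
\[
 d_j(r)\leq c\,\frac{W_j(2r)-W_j(r/2)}{W_j(2r)^{1-\vartheta}}
 \leq c\bigl(W_j(2r)^\vartheta-W_j(r/2)^\vartheta\bigr).
\]

As $\log r$ varies, $\Sigma_{j,r}$ moves with normal speed at most $cd_j(r)$, by
\eqref{eq:radial}, and its boundary moves with speed $O(r)$. Integrating, we
bound the Hausdorff distance:
\begin{equation}\label{eq:hausdorff}
 \dist_H(\Sigma_{j,s},\Sigma_{j,r})\leq c\int_s^rd_j(\tau)\,\frac{d\tau}{\tau}
 \leq cW_j(2r)^\vartheta,\qquad 0<s<r\leq r_0.
\end{equation}

For the constant sequence $M_j=M$, this shows that the tangent cone $C$ is
unique. In general, take $s=r_j$ in \eqref{eq:hausdorff}. For fixed small $r$,
the surfaces $\Sigma_{j,r}$ converge to $r^{-1}M\cap\Sph^3$. Let first
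$j\to\infty$ and then $r\to0$, and use \eqref{eq:small}. This shows that every
limit of $r_j^{-1}M_j$ has the same link as $C$.

Finally, any other singular points of $M_j$ near the origin would tend to the
origin, by (b). Rescaling them to the unit sphere would contradict the smooth
convergence just proved.
\end{proof}

\begin{thebibliography}{CLW}

\bibitem[Al1]{Allard72}
W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2)
\textbf{95} (1972), 417--491.

\bibitem[Al2]{Allard75}
W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior},
Ann. of Math. (2) \textbf{101} (1975), 418--446.

\bibitem[BK1]{BK1}
J.~Bernstein and D.~Ketover, \emph{Minimal equatorial fillings},
arXiv:2609.26701.

\bibitem[BK2]{BK2}
J.~Bernstein and D.~Ketover, \emph{On the Willmore energy of M\"obius bands},
arXiv:2609.26745.

\bibitem[BK3]{BK3}
J.~Bernstein and D.~Ketover, \emph{Minimal equatorial fillings of low index},
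arXiv:2610.00247.

\bibitem[CLW]{CLW}
A.~Carlotto, Y.~Li and Z.~Wang, \emph{Non-persistence of strongly isolated
singularities, and geometric applications}, preprint, 2024.

\bibitem[CM]{CM}
T.~H. Colding and W.~P. Minicozzi~II, \emph{Generic mean curvature flow I:
generic singularities}, Ann. of Math. (2) \textbf{175} (2012), 755--833.

\bibitem[FM]{FM}
P.~M.~N. Feehan and M.~Maridakis, \emph{\L ojasiewicz--Simon gradient
inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine
Angew. Math. \textbf{765} (2020), 35--67.

\bibitem[GP]{GP}
M.~A.~M. Guaraco and D.~Parise, \emph{White's cone over the M\"obius band is
area-minimising}, arXiv:2609.24909.

\bibitem[HL]{HL}
R.~Hardt and F.-H. Lin, \emph{A remark on $H^1$ mappings}, Manuscripta Math.
\textbf{56} (1986), 1--10.

\bibitem[HS1]{HS79}
R.~Hardt and L.~Simon, \emph{Boundary regularity and embedded solutions for the
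oriented Plateau problem}, Ann. of Math. (2) \textbf{110} (1979), 439--486.

\bibitem[HS2]{HS85}
R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated
singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[Ko]{Kondratiev}
V.~A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in
domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16}
(1967), 209--292.

\bibitem[LW]{LW}
Y.~Li and Z.~Wang, \emph{Minimal hypersurfaces for generic metrics in
dimension~8}, arXiv:2205.01047.

\bibitem[LM]{LM}
R.~B. Lockhart and R.~C. McOwen, \emph{Elliptic differential operators on
noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{12}
(1985), 409--447.

\bibitem[Si]{Simon}
L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with
applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983),
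525--571.

\bibitem[Ur]{Urbano}
F.~Urbano, \emph{Minimal surfaces with low index in the three-dimensional
sphere}, Proc. Amer. Math. Soc. \textbf{108} (1990), 989--992.

\bibitem[Wh]{White}
B.~White, \emph{Topics in geometric measure theory}, lecture notes by
O.~Chodosh, Stanford University, 2014.

\end{thebibliography}

\end{document}
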